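\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\def\bfk{\mathbf{k}}\def\K{\mathsf{K}}\def\F{\mathsf{F}}\def\E{\mathsf{E}}
\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\bbP{\mathbb{P}}
\def\cO{\mathcal{O}}\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}
\def\ord{\operatorname{ord}}\def\Pic{\operatorname{Pic}}\def\GL{\operatorname{GL}}

\begin{document}
\title[Two gaps in degree growth]{Two gaps in the degree growth of birational mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero and in every dimension, the degrees $\deg(f^n)$ of the iterates of a birational map are bounded, or comparable to $n$, or bounded from below by a positive multiple of $n^2$. In the linear case, an iterate of $f$ is a projective linear cocycle over a map with bounded degrees.
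\end{abstract}
\maketitle

\section{Slow degree growth}

Let $X$ be a geometrically irreducible projective variety of dimension $d$ over a field $\bfk$, with an ample divisor $H$. The \textbf{degree} of a dominant rational map $f\colon X\dashrightarrow X$ is
\[
\deg(f)=(f^*H)\cdot H^{d-1}.
\]
Up to multiplicative constants, it is submultiplicative and independent of $H$ (see \cite{Da}). We write $a_n\lesssim b_n$ if $a_n\le Cb_n$ for some constant $C$, and $a_n\asymp b_n$ if $a_n\lesssim b_n\lesssim a_n$.

For birational maps of surfaces, $\deg(f^n)$ is bounded, linear, quadratic or exponential \cite{DF}. Hasselblatt and Propp asked whether, in any dimension, a polynomially bounded degree sequence grows like an integral power of $n$ \cite[Question 9.6]{HP}. Cantat asked whether an unbounded one grows at least linearly \cite[Question 3.2]{Ca}. Cantat and Xie \cite{CX} proved that an unbounded sequence tends to infinity when $\operatorname{char}\bfk=0$, and bounded its running maximum from below by a function of inverse Ackermann type when $X=\bbP^d$. Better bounds hold for special maps: $n^{1/d}$ for the running maximum of automorphisms of affine varieties \cite{Ur,CX}, and a linear bound for maps that are not pseudo-regularizable \cite{LU}. Hu \cite{Hu} recently showed that subexponential sequences are $O(n^{2d-2})$; his paper leaves the lower bound open.

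We answer the question of Hasselblatt and Propp for all growth rates below $n^2$, when $\operatorname{char}\bfk=0$. The results are the following (see Theorem~C in \S\ref{sec:gap}).
\begin{itemize}
\item Either $\deg(f^n)$ is bounded, or $\deg(f^n)\asymp n$, or there is $c>0$ such that $\deg(f^n)\ge cn^2$ for every $n\geq 1$.
\item The first two cases occur exactly when an iterate of $f$ is a projective linear cocycle over a birational map with bounded degrees.
\end{itemize}
The maps $(x,xy)$ and $(x,xy,yz)$ show that both gaps are optimal. We do not decide whether exponents larger than $2$ must be integers. Positive characteristic is not covered, because the proof uses the minimal model program and Birkar's boundedness theorems.

\subsection{Twisted maps}
An \textbf{extension} is a finitely generated extension $\K/\bfk$ of fields of characteristic $0$, with $\bfk$ algebraically closed in $\K$, together with an automorphism $\sigma$ of $\K$ such that $\sigma(\bfk)=\bfk$. The main example is $\K=\bfk(X)$, $\sigma=f^*$. Letting $\sigma$ act on $\bfk$ allows us to include generic fibers of invariant fibrations; these are the twisted maps of \cite{AX}.

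An \textbf{intermediate field} is a $\sigma$-invariant field $\bfk\subset\F\subset\K$ which is algebraically closed in $\K$. The extension is \textbf{primitive} if $\bfk$ and $\K$ are the only ones. A \textbf{model} is a normal projective $\bfk$-variety with function field $\K$. We call $\K/\bfk$ uniruled, or of irregularity $0$, if its smooth models are.

\subsection{Degrees and heights}\label{par:heights}
A \textbf{b-divisor} $N$ is a $\Q$-Cartier $\Q$-divisor on some model, identified with its pull-backs; $N_Y$ is its trace on a model $Y$. We write $N\preceq N'$ if $N'-N$ is pseudo-effective. The automorphism $\sigma$ acts on prime divisors and b-divisors, preserving intersection numbers and positivity.

Fix a nef and big b-divisor $H$, let $d$ be the transcendence degree, and set
\[
\deg N=N\cdot H^{d-1},\qquad \delta(n)=\delta_{\K/\bfk}(n)=\deg\sigma^nH .
\]
The extension is \textbf{bounded} if $\delta$ is. By Siu's inequality,
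\begin{equation}\label{eq:siu}
N\preceq C\deg(N)\,H\quad\text{for every nef }N.
\end{equation}
So degrees of nef b-divisors depend on $H$ only up to a bounded factor, and $\delta(n+q)\lesssim\delta(n)\delta(q)$. We also use the standard estimates $\delta(-n)\lesssim\delta(n)^{d-1}$ and $\delta_{\K/\F},\delta_{\F/\bfk}\lesssim\delta_{\K/\bfk}$ (see \cite{Da,AX}).

For a non-zero tuple or matrix $u=(u_i)$ over $\K$ and a prime divisor $E$, set $\log\|u\|_E=\max_i(-\ord_Eu_i)$. These are the coefficients of a semiample b-divisor $N(u)$. Its degree
\[
h(u)=\sum_E\deg(E)\log\|u\|_E
\]
is the projective \textbf{height} of $u$. We write $h(\varphi)=h(1,\varphi)$ for a single function. Then $\delta(n)\asymp\max h(\sigma^n\varphi)$, where $\varphi$ runs over a finite set of generators.

Let $\F$ be an intermediate field, polarized by $H_\F$. One may take $H=H_\F+N(1,x_1,\dots,x_e)$, where $(x_i)$ is a transcendence basis of $\K/\F$. With this choice, the two heights of a tuple of elements of $\F$ differ by a constant factor, and we identify them.

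\section{Primitive extensions}

\begin{thmA}
Let $\K/\bfk$ be a primitive extension such that $\delta$ is subexponential. There is a $\Q$-factorial model whose set of prime divisors is $\sigma$-invariant, and $\delta(n)\asymp n^r$ for some even integer $r\ge0$.
\end{thmA}

As in \cite{CC,LU}, we look for an invariant set of prime divisors. We obtain it from adjoint divisors, in the spirit of the Noether--Fano method. The results of \cite{BCHM} are used over $\bfk$; they hold over any field of characteristic $0$.

\subsection{Invariant sets of divisors}
Let $M$ be a nef b-divisor, defined on a smooth model $Y$, such that $K_Y+M$ is pseudo-effective. Let $S(M)$ be the set of prime divisors of $Y$ which are not in the negative part of the divisorial Zariski decomposition of $K_Y+M$ (see \cite[Chapter III]{Na}). This set does not depend on $Y$, and depends only on the numerical class of $M$. We have
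\begin{equation}\label{eq:S}
\sigma S(M)=S(\sigma M),\qquad S(M)\subset S(M+R)\ \text{ if $R$ is nef.}
\end{equation}
Moreover, $S(M)$ is the set of prime divisors of a $\Q$-factorial model: take a minimal model of $K_Y+M+L$, with $L$ ample and small.

\begin{lem}\label{lem:even}
If $\delta$ is subexponential and a power of $\sigma$ preserves $S(M)$, then $\delta(n)\asymp n^r$ with $r$ even.
\end{lem}
\begin{proof}
Let $Y$ be a $\Q$-factorial model whose set of prime divisors is $S(M)$. After passing to a power, $\sigma$ acts linearly on $N^1(Y)$, preserves a lattice and the pseudo-effective cone, and satisfies $\|\sigma^n\|\asymp\delta(n)$. By Kronecker's theorem we may assume that it is unipotent. For $L$ ample, $\sigma^nL/n^r$ then has a non-zero limit $v$ for some integer $r$, and $\sigma^{-n}L/n^r$ tends to $(-1)^rv$. Both limits are pseudo-effective, so $r$ is even.
\end{proof}

\begin{lem}\label{lem:nonuniruled}
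Let $\F$ be an intermediate field with a nef and big b-divisor $M$ whose numerical class is fixed by a power of $\sigma$. If $\K/\F$ is not uniruled and $\delta_{\K/\bfk}$ is subexponential, then $\delta_{\K/\bfk}(n)\asymp n^r$ with $r$ even.
\end{lem}
\begin{proof}
Let $\pi\colon Y\to Z$ be a morphism between smooth models of $\K$ and $\F$, and let $L$ be very ample on $Z$. By the bound on the length of extremal rays, the minimal model program for $K_Y+3d\,\pi^*L$ takes place over $Z$. It cannot end with a Mori fiber space, since the fibers of $\pi$ are not uniruled. Hence $K_Y+tM$ is pseudo-effective for large $t$, and Lemma~\ref{lem:even} applies to $S(tM)$.
\end{proof}

\subsection{Covering curves}
A \textbf{covering curve} $\Gamma$ is the general member of a family of maps from smooth projective curves to $Y_{\overline\bfk}$ whose images sweep out a dense subset. Constant maps are allowed, so $\Gamma$ induces a covering curve on every quotient of $Y$.

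A model is \textbf{adapted} to $\Gamma$ if $\Gamma$ avoids any given closed subset of codimension $2$. Every sufficiently high model is adapted. Indeed, only finitely many divisors of the total space of the family have an image of codimension $\geq 2$ in $Y$, and it suffices to extract the valuations they induce on $\K$. The number $K_Y\cdot\Gamma$ is always computed on a smooth adapted model; it does not depend on this model.

A finite set of covering curves is \textbf{positive} if the following holds: for every field $\bfk\subsetneq\K_1\subset\K$, algebraically closed in $\K$ but not necessarily invariant, one of the curves satisfies $K_V\cdot\Gamma<0$, where $V$ is a smooth adapted model of $\K_1$. The next statement does not involve $\sigma$. It is proved in the Appendix.

\begin{pro}\label{pro:count}
There are $\gamma>0$ and an integer $J\ge d$, depending only on $d$, with the following property. Let $M$ be big and semiample, with $K_Y+M$ pseudo-effective. Assume that $(K_Y+M)\cdot\Gamma\le\gamma$ for all $\Gamma$ in a positive set. If $R$ is semiample and $R\preceq\gamma M$, then $S(M+R)\setminus S(M)$ has fewer than $J$ elements.
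\end{pro}

\begin{lem}\label{lem:neg}
Let $Y\to Z$ be a Mori fiber space, with $Y$ terminal and $\Q$-factorial. Let $\Gamma$ be a general complete intersection curve in a general fiber $G$. If $\pi\colon Y\dashrightarrow V$ is dominant, $V$ is smooth and projective, and $\bfk(V)\not\subset\bfk(Z)$, then $K_V\cdot\Gamma<0$.
\end{lem}
\begin{proof}
Let $D$ be the trace of $\pi^*K_V$ on $Y$, and let $p\ge1$ be the rank of $\pi|_G$. Since the conormal bundle of $G$ is trivial, pulling back forms gives a non-zero map $\cO_G(D)\to\Omega_G^{[p]}$. We have $D\equiv-aK_Y$ over $Z$ for some $a$, and we must show that $a<0$.

If $a>0$, then $D|_G$ is ample, and the Bogomolov--Sommese theorem \cite[Theorem 7.2]{GKKP} gives $p=\dim G$. Then $K_G-D|_G$ is effective, which is absurd. If $a=0$, then $D|_G$ is torsion. The associated cyclic cover is a klt Fano variety with a non-zero reflexive $p$-form, contradicting \cite{Zh} and \cite[Theorem 5.1]{GKKP}.
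\end{proof}

\subsection{Proof of Theorem A}
If $K_Y$ is pseudo-effective, use $S(0)$. Assume that it is not. Fix an ample divisor $L$ and rational numbers $\theta>1$ and $\tau>0$, and set
\[
M_j=\tau\sum_{|i|\le n+j}\theta^{\,j-|i|}\sigma^iL\qquad(0\le j\le J).
\]
The differences $M_{j+1}-M_j$ and $M_{j+1}-\sigma^{\pm1}M_j$ are semiample. Given $\eta>0$, take $\theta$ close to $1$ and then $n$ large. Since $\delta$ is subexponential, \eqref{eq:siu} gives
\begin{equation}\label{eq:almost}
M_J-M_0\preceq\eta M_0 .
\end{equation}
Finally choose $\tau$ so that $K_Y+M_0$ is pseudo-effective but not big; this threshold is rational by \cite{BCHM}.

Take a minimal model of $K_Y+M_0$, and run the program for the canonical divisor over the base of its Iitaka fibration. We get a terminal Mori fiber space $Y'\to Z$ such that $K_{Y'}+M_{0,Y'}\equiv0$ over $Z$. Its general fibers belong to a bounded family \cite[Theorem 1.1]{B1}. So we can choose $\Gamma$ as in Lemma~\ref{lem:neg} with
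\[
(K_Y+M_0)\cdot\Gamma=0,\qquad M_0\cdot\Gamma\le c(d).
\]
For $0\le i\le d$, let $\Gamma_i$ be the translate of $\Gamma$ such that $N\cdot\Gamma_i=\sigma^iN\cdot\Gamma$ for all $N$. Since $K_Y\cdot\Gamma_i=K_Y\cdot\Gamma$,
\[
(K_Y+M_0)\cdot\Gamma_i=(\sigma^iM_0-M_0)\cdot\Gamma\le(M_J-M_0)\cdot\Gamma\le\eta\,c(d).
\]

The fields $\bigcap_{0\le i\le j}\sigma^{-i}\bfk(Z)$ are algebraically closed in $\K$ and decrease with $j$. Two consecutive ones coincide for some $j<d$. This field is invariant, so it equals $\bfk$ by primitivity. Thus every $\K_1\ne\bfk$ satisfies $\sigma^i\K_1\not\subset\bfk(Z)$ for some $i\le d$. By Lemma~\ref{lem:neg}, the set $\{\Gamma_i\}$ is positive.

For $\eta$ small in terms of $d$, Proposition~\ref{pro:count} shows that $S(M_J)\setminus S(M_0)$ has fewer than $J$ elements. Hence $S(M_j)=S(M_{j+1})$ for some $j<J$. By \eqref{eq:S}, this set is invariant under $\sigma^{\pm1}$, and Lemma~\ref{lem:even} concludes the proof.\qed

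\section{Linear cocycles}

In this section, $\F$ is an intermediate field of $\K/\bfk$, and $e$ is the transcendence degree of $\K/\F$.

\begin{thmB}
Assume that $\F/\bfk$ and $\K/\F$ are bounded, and that $\K/\F$ has irregularity $0$. Then $\delta_{\K/\bfk}$ is bounded, or $\delta_{\K/\bfk}(n)\asymp|n|$ for $n\neq 0$.
\end{thmB}

\subsection{Stable spaces}
A \textbf{stable space} is a non-zero, finite dimensional $\F$-subspace $W\subset\K$ such that $\sigma W=aW$ for some $a\in\K^\times$. It \textbf{generates} $\K$ if the ratios of its elements generate $\K$ over $\F$. Products of stable spaces are stable. For a basis $u$ of $W$, written as a column, define $A\in\GL_r(\F)$ by $\sigma u=aAu$. Then $\sigma^nu$ is proportional to $A_nu$, where
\begin{equation}\label{eq:cocycle}
A_1=A,\qquad A_{n+q}=\sigma^q(A_n)A_q\qquad(n,q\in\Z).
\end{equation}

The first lemma is a twisted form of Weil's regularization theorem.

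\begin{lem}\label{lem:weil}
Assume that $\K/\F$ is bounded. After replacing $\sigma$ by a power:
\begin{enumerate}
\item $\sigma$ fixes the numerical class of a nef and big b-divisor of $\K/\F$;
\item if $\K/\F$ has irregularity $0$, then $\K$ is generated by a stable space, and $\sigma$ is a semilinear automorphism of a smooth model $Y$ of $\K/\F$ which acts trivially on $\Pic(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Extend $\sigma$ to $\overline\F$. We may work over $\overline\F$, and sum over Galois conjugates at the end. Let $L$ be very ample on a smooth model. The linear systems $\sigma^n|L|$, $n\in\Z$, have bounded degree. So the closure of their union in the space of effective divisors is of finite type.

The strict transform by $\sigma$ is generically injective on this closure, and maps general members of $\sigma^n|L|$ into $\sigma^{n+1}|L|$. It therefore permutes the components of maximal dimension. Choose one, and resolve the base ideal of this family of divisors. The moving parts form a family without base points, so their class $M$ is nef. On this model and all higher ones, $M$ is the class of the strict transform of a general member; hence a power of $\sigma$ fixes $M$. The class $M$ is big because the family contains one of the systems $\sigma^n|L|$.

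(2) Now $\sigma(qM)\sim qM$ for divisible $q$, so $W=H^0(qM)$ is stable. It generates $\K$ for large $q$. Then $\sigma$ acts on the image in $\bbP(W)$ and on its functorial resolution $Y$. The group $\Pic(Y)$ is finitely generated and the orbits of $\sigma$ in $N^1(Y)$ are bounded. So $\sigma$ has finite order on $\Pic(Y)$.
\end{proof}

\begin{lem}\label{lem:wronski}
For each $r$ there is a constant $C_r$ such that
\[
h(Au)-h(u)\le h(A)\le h(Au)+C_r(1+h(u))
\]
for all $A\in\GL_r(\F)$ and all $u\in\K^r$ with entries linearly independent over $\F$.
\end{lem}
\begin{proof}
The first inequality is clear. For the second, normalize $u_1=1$. Fix a smooth model of $\K/\bfk$ on which $H$ is defined and which maps to a model of $\F$. Let $\partial_1,\dots,\partial_e$ be the derivations attached to a transcendence basis of $\K/\F$. At all but finitely many vertical prime divisors $E$, the $\partial_i$ are regular and $\F$ contains a uniformizer. So there is a fixed effective divisor $R$ such that $\ord_E\partial_i\varphi\ge\ord_E\varphi-\ord_ER$ for all $\varphi$ and all vertical $E$.

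Some generalized Wronskian matrix $P=(\partial^{\alpha_j}u_i)$, with $|\alpha_j|<r$, is invertible. The entries of $AP$ are derivatives of those of $Au$. Hence, for vertical $E$,
\[
\log\|A\|_E\le\log\|Au\|_E+r\ord_ER+\log^+\|P^{-1}\|_E .
\]
This also holds for horizontal $E$, where $\|A\|_E=1\le\|u\|_E=\|Au\|_E$. Multiply by $\deg E$ and sum. Since $h(\partial_i\varphi)\le2h(\varphi)+O(1)$, the last two terms contribute at most $C_r(1+h(u))$.
\end{proof}

In particular, if a stable space generates $\K$, its cocycle satisfies
\begin{equation}\label{eq:deltaA}
\delta_{\K/\bfk}(n)\asymp\delta_{\F/\bfk}(n)+h(A_n).
\end{equation}

\subsection{Proof of Theorem B}\label{par:local}
Assume that $\F/\bfk$ is bounded. By Lemma~\ref{lem:weil}, after passing to a power, we can polarize $\F$ by an invariant class. Then $\sigma$ permutes the prime divisors of $\F/\bfk$ of positive degree, and preserves their degrees. Let $W$ be any stable space. Only finitely many orbits $O$ contain a divisor $D$ with $A\notin\GL_r(\cO_D)$. For each orbit, fix $D\in O$.

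\subsubsection{Infinite orbits}
For $|j|$ large, $\sigma^jA\in\GL_r(\cO_D)$. So the double coset of $T_q=A_qA_{-q}^{-1}$ under $\GL_r(\cO_D)$ does not depend on $q\gg0$. At a divisor of $O$, the product $A_n$ involves the values of $A$ at $n$ consecutive divisors of $O$. Among these windows, $n+O(1)$ contain all the divisors where $A$ degenerates, and $O(1)$ contain only some of them. Thus
\[
\sum_{E\in O}\log\|A_n^{\pm1}\|_E=n\log\|T_q^{\pm1}\|_D+O(1).
\]
We set $c_O(W)=\log\|T_q\|_D+\log\|T_q^{-1}\|_D$, a non-negative integer.

\subsubsection{Finite orbits}
Let $p$ be the period and $\hat\F$ the completion at $D$. Then $\Phi=(a^{-1}\sigma)^p$ is a bijection of $W\otimes\hat\F$, semilinear over an isometric automorphism of $\hat\F$. It has a slope decomposition $\bigoplus_{s\in\Q}W_s$: on $W_s$, the map $\Phi^n$ multiplies norms by $\exp(ns)$ up to a bounded factor, for $n\in\Z$ (see \cite[Chapter 14]{Ke}). Thus
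\[
\sum_{E\in O}\log\|A_n^{\pm1}\|_E=n\max_{W_s\ne0}(\pm s)+O(1).
\]
We let $c_O(W)$ be the difference between the largest and the smallest slope.

\subsubsection{Conclusion}
Since $A_{-n}=\sigma^{-n}(A_n^{-1})$, summing over the orbits gives numbers $\lambda^\pm(W)\ge0$ such that, for $n\geq 0$,
\begin{equation}\label{eq:lambda}
n\lambda^\pm(W)\le h(A_{\pm n})\le n\lambda^\pm(W)+O(1).
\end{equation}
The first inequality has no error term because $h(A_{\pm n})$ is subadditive. Moreover,
\begin{equation}\label{eq:nu}
\nu(W):=\lambda^+(W)+\lambda^-(W)=\sum_O\deg(D)\,c_O(W).
\end{equation}
As $h(A^{-1})\le(r-1)h(A)$ on $\GL_r$, the numbers $\lambda^\pm(W)$ vanish together. Theorem B follows from Lemma~\ref{lem:weil} and \eqref{eq:deltaA}.\qed

\subsection{A Northcott property}
We keep the setting of \S\ref{par:local}. The next result is in the spirit of the descent theorems of \cite{CH}.

\begin{pro}\label{pro:northcott}
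Assume that $\F/\bfk$ and $\K/\F$ are bounded, and that every $\varphi\in\K$ for which $h(\sigma^n\varphi)$ is bounded lies in $\F$. Then the dimension of a stable space $W$ is bounded in terms of $\nu(W)$.
\end{pro}

We argue by induction on $e$. If $\nu(W)=0$, the ratios of elements of $W$ lie in $\F$, so $\dim W=1$. We may therefore fix an orbit $O$ such that $c_O(W_0)>0$ for some stable $W_0$.

For a field $\tilde\F\supset\F$, let $\tilde\F\K$ be the fraction field of $\tilde\F\otimes_\F\K$. Call a field $\tilde\F\subset\E\subset\tilde\F\K$ \textbf{good} if $\dim_\E\E W$ is bounded in terms of $\nu(W)$, for all stable $W$. We first construct a good field of transcendence degree $<e$ over some $\tilde\F$. By \eqref{eq:nu}, a bound in terms of $c_O(W)$ is enough.

\subsubsection{A good field when $O$ is finite}
Take $\tilde\F=\hat\F$. Slope decompositions are compatible with products of stable spaces. So the rule which gives weight $s-s'$ to $x/y$, for non-zero $x\in W_s$ and $y\in W_{s'}$, is well defined and independent of $W$. Together with $0$, the ratios of weight $0$ form a field $\E$. Clearing denominators shows that ratios of distinct weights are linearly independent over $\E$.

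A ratio of non-zero weight exists because $c_O(W_0)>0$, and it is transcendental over $\E$. So $\E$ has transcendence degree $<e$. The field generated by all the ratios is generated over $\hat\F$ by finitely many of them. By linear independence, their weights generate the group of all weights, which is therefore $\alpha\Z$ for some $\alpha>0$. Elements of one $W_s$ are proportional over $\E$, so $\dim_\E\E W\le1+c_O(W)/\alpha$.

\subsubsection{A good field when $O$ is infinite}
Let $\F^*\subset\K^*$ be ultrapowers along a non-principal ultrafilter on the positive integers. The valuation $\ord_D$ gives a valuation $v$ of $\F^*$, with ring $\cO^*$, maximal ideal $(t)$ and residue field $\kappa$. Since $\K/\F$ is bounded, the automorphism $(\sigma^q)_q$ of $\K^*$ preserves the subfield $\F^*\K$. Consider the embeddings
\[
\iota_\pm\colon\K\to\F^*\K,\qquad\iota_\pm(\varphi)=(\sigma^{\pm q}\varphi)_q .
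\]
As $O$ is infinite, $\iota_\pm(\F)\subset\cO^*$. For a smooth model $Y$ of $\K/\F$, the base change $Y_\pm$ along $\iota_\pm$ is smooth and projective over $\cO^*$, with function field $\F^*\K$. Its special fiber defines a valuation $v_\pm$, independent of $Y$: if $a_i\in\F^*$ and the $\varphi_i\in\K$ are linearly independent over $\F$, then
\[
v_\pm\Big(\sum a_i\,\iota_\pm(\varphi_i)\Big)=\min v(a_i).
\]
View $\tilde\F=\kappa$ as an extension of $\F$ through $\iota_+$. The residue field of $v_+$ is $\kappa\K$.

Let $u$ be a basis of a stable space $W$, and let $c=c_O(W)$. Rescaling the matrix $(T_q)_q$, we can write
\begin{equation}\label{eq:T}
b\,\iota_+(u)=T\iota_-(u),\qquad b\in\F^*\K,
\end{equation}
where $T$ and $t^cT^{-1}$ have entries in $\cO^*$ and are non-zero modulo $t$. If $v_+=v_-$, then $T$ is invertible over $\cO^*$ and $c=0$. The space $W_0$ shows that $v_+\ne v_-$.

Consequently, the center $z$ of $v_+$ on $Y_-$ is a non-generic point of the special fiber. As $Y$ varies, the residue fields $\kappa(z)\subset\kappa\K$ form a directed family. Their union $\E$ has transcendence degree $<e$ over $\kappa$.

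Given $W$, choose $Y$ on which $W$ defines a morphism. After dividing $u$ by a suitable entry, the entries of $\iota_-(u)$ lie in $\cO_z$ and one of them is $1$. By \eqref{eq:T}, the entries of $w=T\iota_-(u)$ lie in $\cO_z$ and all have valuation $\beta=v_+(b)$. Applying $T^{-1}$ shows that $0\le\beta\le c$. The ideal $\mathfrak m_z$ has at most $e+1$ generators, and $v_+\ge1$ on it. So the residues of the $w_i/t^\beta$ span a $\kappa(z)$-space of dimension at most
\[
\operatorname{length}(\cO_z/\mathfrak m_z^{c+1})\le(c+1)^{e+1}.
\]
These residues are the $u_i\in\kappa\K$, up to a common non-zero factor. Hence $\E$ is good.

\subsubsection{Intersections of good fields}
Enlarge $\tilde\F$ to an uncountable algebraically closed field $\Omega$, and extend $\sigma|_\F$ to $\Omega$. From now on we consider good fields which are algebraically closed in $\Omega\K$; they define fibrations of $Y_\Omega$. We claim that if $\E_1$ and $\E_2$ are good, so is $\E_1\cap\E_2$.

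Start from $Z_0=\{x\}$, with $x$ very general. Let $Z_{i+1}$ be the closure of the union of the fibers of $\E_1$ or $\E_2$, alternately, through general points of $Z_i$. The sequence is constant after $2e$ steps. The last variety $Z(x)$ is saturated for both fibrations, so it does not change when $x$ moves in a fiber of either. Its Chow coordinates thus lie in $\E_1\cap\E_2$. Hence $Z(x)$ contains the fiber of $\E_1\cap\E_2$ through $x$.

Suppose that $\dim_{\E_j}\E_jW\le r$ for $j=1,2$. By the Wronskian formula, the coordinates of $s\in\Omega\otimes W$ in a basis of $\E_jW$ are obtained from $s$ by differential operators of order $<r$, regular at $x$. These coordinates are constant on the fibers of $\E_j$. So if $s$ vanishes to order $l+r$ along $Z_i$, it vanishes to order $l$ along $Z_{i+1}$. Therefore $s$ vanishes on $Z(x)$ as soon as its order at $x$ exceeds $2er$. The rank of $W$ over $\E_1\cap\E_2$ is then at most $(2er+1)^e$, which proves the claim.

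\subsubsection{End of the proof}
By the claim, there is a smallest good field. It is invariant under $\sigma$ and under $\operatorname{Aut}(\Omega/\F)$, so its fibration is defined over $\F$. It is thus of the form $\Omega\K_1$, for an intermediate field $\F\subset\K_1\subsetneq\K$. The rank $r=\dim_{\K_1}\K_1W$ is bounded in terms of $\nu(W)$.

Choose a basis of $\K_1W$ in $W$. Let $W'\subset\K_1$ be the $\F$-span of the determinants, in this basis, of all $r$-tuples of elements of $W$. The space $W'$ is stable, and its cocycle is a quotient of that of $\bigwedge^rW$; hence $\nu(W')\le r\nu(W)$. It contains the coordinates of all elements of $W$, so $\dim W\le r\dim W'$. The induction hypothesis for $\K_1$ bounds $\dim W'$.\qed

\section{Between linear and quadratic growth}\label{sec:gap}

\begin{thmC}
Let $f$ be a dominant rational self-map of a geometrically irreducible projective variety $X$ over a field of characteristic $0$. Exactly one of the following holds:
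\begin{enumerate}
\item $\deg(f^n)$ is bounded;
\item $\deg(f^n)\asymp n$;
\item there is $c>0$ such that $\deg(f^n)\ge cn^2$ for all $n\ge1$.
\end{enumerate}
Moreover, \emph{(1)} or \emph{(2)} holds if and only if, over the algebraic closure, an iterate of $f$ is birationally conjugate to the restriction of a map
\[
(b,x)\longmapsto(g(b),A(b)x)
\]
to an invariant subvariety of $B\times\bbP^{r-1}$ dominating $B$. Here $g$ is a birational map of a variety $B$ with $\deg(g^n)$ bounded, and $A$ is an invertible matrix of rational functions on $B$.
\end{thmC}

A map of this form has at most linear growth, because $h(A_n)\le\sum_{i<n}h(\sigma^iA)$. From now on, we assume that $\bfk$ is algebraically closed and that
\begin{equation}\label{eq:hyp}
\liminf_{n\to+\infty}\deg(f^n)/n^2=0 .
\end{equation}
By submultiplicativity, this hypothesis passes to iterates and the degrees are subexponential. In particular $f$ is birational, since its topological degree $e_f$ satisfies $e_f^n\lesssim\deg(f^n)^d$.

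\subsection{Reduction to a cocycle}
Set $\K=\bfk(X)$ and $\sigma=f^*$. Let $\F$ be the set of $\varphi\in\K$ for which $h(\sigma^n\varphi)$ is bounded. The height of a root of a polynomial is bounded in terms of its coefficients, so $\F$ is an intermediate field. The extension $\F/\bfk$ is bounded, and $\F$ does not change if $\sigma$ is replaced by a power.

Let $\K_1\subset\K_2\subset\K_3$ be intermediate fields. From \eqref{eq:hyp} we get three facts.
\begin{itemize}
\item[(a)] If $\K_2/\K_1$ is primitive, it is bounded (Theorem A).
\item[(b)] If $\K_2/\K_1$ is bounded and $\K_3/\K_2$ is not uniruled, then $\K_3/\K_1$ is bounded (Lemmas~\ref{lem:weil} and \ref{lem:nonuniruled}).
\item[(c)] If $\F\subset\K_1$, then $\K_1/\F$ has irregularity $0$.
\end{itemize}
For (c), the Stein factorization of the Albanese map of $\K_1/\F$ defines an intermediate field which is not uniruled over $\F$. By (b) it is bounded over $\bfk$, so it equals $\F$.

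\emph{It suffices to prove that $\K/\F$ is bounded.} Theorem B then gives (1) or (2), and a stable space that generates $\K$ gives the required conjugacy.

Suppose that $\K/\F$ is unbounded. In a maximal chain of intermediate fields from $\F$ to $\K$, take the first one which is unbounded over $\F$. Rename it $\K$, and let $\K'$ be its predecessor. Then $\K'/\F$ is bounded, and $\K/\K'$ is primitive and bounded. By (b), $\K/\K'$ is uniruled. Its Albanese map is therefore not generically finite, hence is constant by primitivity.

By Lemma~\ref{lem:weil}, we can pass to a power of $\sigma$ so that:
\begin{itemize}
\item $\F/\bfk$ has an invariant polarization, which we extend to $\K'$ as in \S\ref{par:heights};
\item $\sigma$ is an automorphism of a smooth model $Y$ of $\K'/\F$, trivial on $\Pic(Y)$;
\item $\K$ is generated by a stable $\K'$-space, with cocycle $A_n\in\GL_r(\K')$.
\end{itemize}
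Fix a smooth model $X'$ of $\K'/\bfk$ with a morphism $X'\to B$ to a model of $\F$, whose generic fiber is $Y$. Let $L$ be very ample on $X'$. For a b-divisor $N$ of $\K'/\bfk$, let $\rho(N)$ be the degree of $N_{X'}|_Y$ with respect to $L$. It satisfies $\rho(\sigma N)=\rho(N)$, and $\rho(N)\lesssim\deg N$ for nef $N$.

Set $N_n=N(A_n)$. We have
\begin{equation}\label{eq:Nn}
N_{n+q}\le N_q+\sigma^qN_n,\qquad\liminf\frac{\deg N_n}{n^2}=0,\qquad\rho(N_n)\asymp n\ \ (n\gg0).
\end{equation}
The first relation is \eqref{eq:cocycle}. The second follows from \eqref{eq:deltaA} for $\K/\bfk$. The third follows from \eqref{eq:deltaA} and Theorem~B for the unbounded extension $\K/\F$.

\subsection{Approximation by stable spaces}
For a nef b-divisor $N$ of $\K'/\bfk$, Theorem B gives $\deg\sigma^nN=O(|n|)$. We define its two \textbf{drifts} by
\[
\omega^\pm(N)=\limsup_{n\to+\infty}\frac2{n^2}\sum_{i=0}^{n-1}\deg\sigma^{\pm i}N .
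\]
They do not change if $N$ is replaced by an average of finitely many translates $\sigma^iN$.

\begin{pro}\label{pro:approx}
There is a constant $C$ and, for each integer $m\ge2$, a constant $C_m$, with the following property. For every semiample $N$ with $\rho(N)=1$:
\begin{enumerate}
\item there is a stable $\F$-space $W\subset\K'$ such that
\[
\dim W\ge m-1,\qquad\lambda^\pm(W)\le2m\,\omega^\pm(N)+C;
\]
\item for every $n\ge1$,
\[
n\,\omega^\pm(N)\le\max_{|i|\le C_m}\deg\sigma^{\pm n+i}N+\frac{Cn}m+C_m\deg N .
\]
\end{enumerate}
\end{pro}

The coefficient $1$ in front of the maximum will be essential. The proof uses Demailly's idea of approximation by multiplier ideals; see \cite[Chapter 9]{La} for their properties.

\subsubsection{An invariant ideal}
Let $M$ be semiample, and let $\mu\colon X''\to X'$ be a log resolution on which it is defined. The divisor $G=\mu^*M_{X'}-M$ is effective and exceptional. Set
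\[
\cJ(M)=\mu_*\cO(K_{X''/X'}-\lfloor G\rfloor).
\]
This is the multiplier ideal of $\mathfrak a^{1/q}$, where $\mathfrak a$ is the base ideal of $|qM|$ on $X'$. It is trivial in codimension $1$, and it decreases when a semiample b-divisor is added to $M$. Subadditivity gives $\mathfrak a\subset\cJ(M)^q$, that is,
\begin{equation}\label{eq:subadd}
\ord_E\cJ(M)\le\ord_EG\quad\text{for all }E.
\end{equation}
By Nadel vanishing, there is a line bundle on $Y$, depending only on $m$, whose product with $\cJ(M)|_Y$ is globally generated whenever $\rho(M)\le2m$. Choose an integer $T$ larger than the dimension of its space of sections, and set
\[
M_j=\frac m{2T+1}\sum_{|i|\le T+j}\sigma^iN\qquad(0\le j\le T).
\]
The ideals $\cJ_j=\cJ(M_j)|_Y$ decrease, and $\sigma^{\pm1}\cJ_j\supset\cJ_{j+1}$. By the choice of $T$, we have $\cJ_j=\cJ_{j+1}$ for some $j<T$. This ideal is $\sigma$-invariant. Put $M=M_j$ and $m'=\rho(M)\in[m,2m]$, so that $\omega^\pm(M)=m'\omega^\pm(N)$.

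\subsubsection{The space $W$}
Round the class of $M_{X'}$ in $N^1(X')$ to get a line bundle $\cL$ such that $\cL-M_{X'}-c_1L$ and $c_2L-(\cL-M_{X'})$ are ample. Here $c_1<c_2$ are large constants which depend only on $X'\to B$ and $L$. Set
\[
U=H^0(X',\cO(K_{X'}+\cL)\otimes\cJ(M)),\qquad W=H^0(Y,\cO(K_Y+\cL)\otimes\cJ_j).
\]
A rational section of $K_{X'}+\cL$ embeds both spaces in $\K'$. The space $W$ is stable, because $\sigma$ fixes $\cJ_j$ and acts trivially on $\Pic(Y)$. Its dimension is bounded in terms of $m$.

Nadel vanishing and Castelnuovo--Mumford regularity show that the sheaf defining $U$ is globally generated, and so is its direct image on $B$. Thus $U$ spans $W$ over $\F$. A general curve $Z\subset Y$ cut out by members of $|L|$ avoids the zeros of $\cJ_j$. By Nadel vanishing and the Koszul complex, $W$ surjects onto $H^0(Z,K_Y+\cL)$. This line bundle has degree at least $\deg K_Z+m$, so $\dim W\ge m-1$.

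\subsubsection{Heights}
Identify $U$ with one of its bases. By global generation and \eqref{eq:subadd}, and because $K_{X'}+\cL-M_{X'}$ is ample, we have $M\preceq N(U)$. On the other hand $G-\lfloor G\rfloor\le K_{X''/X'}$, so on every high log resolution
\[
N(U)\preceq K_{X''}+\mu^*\cL-\lfloor G\rfloor\preceq M+2K_{X''}+\mu^*(c_2L-K_{X'}).
\]
Intersect with $(\sigma^{-n}H)^{\dim X'-1}$, choosing $X''$ on which $\sigma^{-n}H$ is defined. The contribution of $K_{X''}$ does not depend on $X''$ or on $n$. Therefore
\begin{equation}\label{eq:compare}
\deg\sigma^nM\le h(\sigma^nU)\le\deg\sigma^nM+C(1+|n|)\qquad(n\in\Z),
\end{equation}
with $C$ independent of $m$ and $N$.

Choose an $\F$-basis $u$ of $W$ in $U$. Since heights on $\F$ are invariant,
\[
h(\sigma^nu)\le h(\sigma^nU)\le h(\sigma^nu)+O(1).
\]
So $h(\sigma^{\pm n}U)=n\lambda^\pm(W)+O(1)$ by Lemma~\ref{lem:wronski} and \eqref{eq:lambda}. Averaging \eqref{eq:compare} gives
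\[
m'\omega^\pm(N)\le\lambda^\pm(W)\le m'\omega^\pm(N)+C,
\]
which proves (1). The first inequality of \eqref{eq:lambda} and Lemma~\ref{lem:wronski} also give
\[
n\,m'\omega^\pm(N)\le n\lambda^\pm(W)\le h(\sigma^{\pm n}U)+C_{\dim W}(1+h(U)).
\]
Insert \eqref{eq:compare} and divide by $m'$. The b-divisor $M/m'$ is an average of translates $\sigma^iN$ with $|i|\le2T$. By \eqref{eq:siu}, $1+\deg M$ is at most $\deg N$ times a constant depending on $m$. This proves (2).\qed

\subsection{Proof of Theorem C}
Set $\Lambda=\inf_{q\ge1}\omega^-(N_q)/q$. Cut $[0,n)$ into intervals of length $q$ and two short ends, apply \eqref{eq:Nn}, and average over the $q$ possible cuts. We get
\[
N_n\preceq\frac1q\sum_{l=0}^{n-1}\sigma^lN_q+\sum_{l=0}^{q-1}\big(\sigma^lN_1+\sigma^{n-1-l}N_1\big).
\]
Apply $\sigma^{i-n}$ and take degrees. The last sum contributes $O(n)$. So, for every fixed $i$,
\begin{equation}\label{eq:half}
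\limsup_{n\to+\infty}\frac{\deg\sigma^{i-n}N_n}{n^2}\le\frac\Lambda2 .
\end{equation}

From now on, $n$ runs through a sequence along which $\deg N_n=o(n^2)$. Apply Proposition~\ref{pro:approx}(2), with the minus sign, to $N_n/\rho(N_n)$. Since $\rho(N_n)\asymp n$,
\[
\Lambda\le\limsup\frac{\omega^-(N_n)}n\le\frac\Lambda2+O(1/m).
\]
As $m$ is arbitrary, $\Lambda=0$ and $\omega^-(N_n)=o(n)$.

By \eqref{eq:half}, we now have $\deg\sigma^{-n}N_n=o(n^2)$. Also $\deg\sigma^iN_n=o(n^2)$ for fixed $i$, by \eqref{eq:siu}. So the same inequality with the plus sign, applied to $\sigma^{-n}N_n/\rho(N_n)$, gives $\omega^+(N_n)=o(n)$.

Thus both drifts of $N_n/\rho(N_n)$ tend to $0$. For every $m$, Proposition~\ref{pro:approx}(1) then provides a stable space $W\subset\K'$ with $\dim W\ge m-1$ and $\nu(W)\le2C+1$. This contradicts Proposition~\ref{pro:northcott}. Hence $\K/\F$ is bounded, and Theorem C is proved.\qed

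\section{Appendix: Proof of Proposition \ref{pro:count}}

Birkar proved that rationally connected $\epsilon$-lc Calabi--Yau pairs are bounded in codimension one \cite{B3}, building on \cite{BDS}. We need a variant for pairs which are only close to being Calabi--Yau, and we obtain it by a similar induction on fibrations.

\subsection{Boundedness theorems}
Let $0<\epsilon<1$. For a semiample b-divisor $M$, the notation $(Y,B+M)$ refers to the generalized pair with nef part $M$. Replacing $M$ by a general member of $|qM|/q$, with $q$ large, can only decrease log discrepancies, and preserves the $\epsilon$-lc property. So theorems about usual pairs apply.

We call $Y$ \textbf{$c$-bounded} if $Y_{\overline\bfk}$ is given with a very ample divisor $H$ such that $H^{\dim Y}\le c$. In this appendix, degrees refer to such an $H$. For an effective divisor $T$, a general linear projection shows that $\deg(T)H-T$ is $\Q$-linearly equivalent to an effective divisor. We use three theorems of Birkar, over $\overline\bfk$. In each, $(Y,\Delta)$ is a projective $\epsilon$-lc pair of dimension $d$.
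\begin{itemize}
\item[(B1)] If $Y$ is $c$-bounded and $\deg\Delta\le c$, then $(Y,\Delta+T)$ is lc for every effective $\Q$-Cartier $T$ whose degree is small in terms of $d,\epsilon,c$ \cite[Theorem 1.8]{B1}.
\end{itemize}
In the next two, $\pi\colon Y\to Z$ is a contraction, $K_Y+\Delta\sim_\Q\pi^*P$, and $-K_Y$ is big over $Z$.
\begin{itemize}
\item[(B2)] If $(Z,H)$ is $c$-bounded and $H-P$ is ample, then $Y$, together with the components of $\Delta$ of coefficient $\ge1/2$, belongs to a bounded family depending only on $d,\epsilon,c$ \cite[Theorem 1.3]{B2}.
\item[(B3)] The coefficients of the discriminant b-divisor of $\pi$ are at most $1-\epsilon'$, where $\epsilon'>0$ depends only on $d,\epsilon$ \cite[Theorem 1.1]{B3}.
\end{itemize}

\begin{lem}\label{lem:small}
There is $\tau=\tau(d,\epsilon,c)>0$ with the following property. Let $(Y,\Delta)$ be $\epsilon$-lc and $c$-bounded, with $K_Y+\Delta$ $\Q$-effective of degree $\le\tau$. If $T\ge0$ is $\Q$-Cartier of degree $\le\tau$, then $(Y,\Delta+T)$ is $\epsilon/2$-lc and $(2d+1)H-T$ is ample.
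\end{lem}
\begin{proof}
Adjunction on a curve section bounds $\deg(-K_Y)$, hence $\deg\Delta$. The first assertion follows from (B1) applied to $2T$. Next, choose an effective divisor $T'\sim_\Q2\tau H-T-(K_Y+\Delta)$. For small $\tau$, the pair $(Y,\Delta+T')$ is klt, and its log canonical class is $2\tau H-T$. By the bound on the length of extremal rays, $(2d+2\tau)H-T$ is nef.
\end{proof}

\subsection{A bounded model}
Let $M$ be big and semiample. Let $B$ be a finite sum of prime divisors of $\K/\bfk$ with rational coefficients in $[0,1-\epsilon]$. On any model, we also write $B$ for the sum of the terms which appear there. A model is \textbf{high} if it is smooth, $M$ is defined on it, the components of $B$ are disjoint smooth divisors on it, and it is adapted to the curves under consideration. For $0\le t\le1$, passing to a higher model changes $K_Y+t(B+M)$ by an effective exceptional divisor.

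\begin{pro}\label{pro:bounded}
There are $\gamma_0,c>0$, depending only on $d$ and $\epsilon$, with the following property. Assume that $K_Y+B+M$ is pseudo-effective on high models, and that
\[
(K_Y+B+M)\cdot\Gamma\le\gamma
\]
for all $\Gamma$ in a positive set, where $0<\gamma\le\gamma_0$. Then there is a $c$-bounded $\Q$-factorial model $Y^\flat$ such that $(Y^\flat,B+M)$ is $\epsilon/2$-lc and $\deg(K_{Y^\flat}+B+M_{Y^\flat})\le c\gamma$.
\end{pro}

We argue by induction on $d$, the case $d=0$ being trivial. Implicit constants depend only on $d$ and $\epsilon$, and $\gamma$ is small.

\subsubsection{A fibration}
Let $t\le1$ be the pseudo-effective threshold of $K_Y+t(B+M)$, and set $\Delta=t(B+M)$. Some $\Gamma$ in the positive set has $K_Y\cdot\Gamma\le-1$. Then $0\le(K_Y+\Delta)\cdot\Gamma\le t\gamma-(1-t)$, so $1-t\le\gamma$.

By \cite{BCHM}, $t$ is rational and $(Y,\Delta)$ has a good minimal model $Y'$, which is $\epsilon$-lc. Let $\pi\colon Y'\to Z$ be its Iitaka fibration; then $\dim Z<d$. On high models dominating $Y'$,
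\[
K_Y+\Delta\sim_\Q\pi^*P+N,
\]
where $P$ is effective and ample on $Z$, and $N$ is effective and exceptional over $Y'$. The log discrepancy $a(E)$ of $(Y',\Delta)$ at a prime divisor $E$ satisfies $\epsilon\le a(E)\le1+\ord_EN$.

Apply the canonical bundle formula \cite{Am} to $(Y',\Delta)$, with $M$ replaced by a general member. On models $Z_1\to Z$ it reads
\[
P\sim_\Q K_{Z_1}+\sum b_DD+M_Z,
\]
where $M_Z$ is the trace of a nef b-divisor. By (B3), $b_D\le1-\epsilon'$.

Say that $E$ lies over a prime divisor $D$ of $\bfk(Z)$ if $\ord_E$ restricts to $m_E\ord_D$ with $m_E\ge1$. In that case,
\begin{equation}\label{eq:disc}
a(E)\ge m_E(1-b_D).
\end{equation}
Let $g_D$ be the minimum of $\ord_E(N)/m_E$ over these $E$. It is attained on any high model which maps to a model containing $D$. We have $g_D=0$ if $D$ is a divisor of $Z$. Also $b_D+g_D\ge0$, by \eqref{eq:disc}.

\subsubsection{Induction on the base}
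Set
\[
\beta_D=\max\big(0,\ b_D+\min(g_D,\epsilon'/2)\big),\qquad B_Z=\sum\beta_DD .
\]
This sum is finite. Indeed, the $b_D$ are the crepant coefficients of a log smooth pair with coefficients $\le1-\epsilon'$, so only finitely many exceptional $D$ have $b_D>-\epsilon'/2$. Moreover,
\begin{equation}\label{eq:beta}
\beta_D\le1-\epsilon'/2,\qquad\min(g_D,\epsilon'/2)\le\beta_D-b_D\le g_D .
\end{equation}
On a model where $M_Z$ is defined, choose an ample $\Q$-divisor $L$ with $L\cdot\Gamma\le\gamma$ for all our curves. Then $M_Z+L$ is big and semiample. On high models $Z_1$,
\[
K_{Z_1}+B_Z+M_Z+L\sim_\Q P+G+L,\qquad G=\sum(\beta_D-b_D)D\ge0 .
\]
By \eqref{eq:beta}, $\pi^*G\le N$ outside the preimage of a subset of codimension $2$ in $Z_1$, which the curves avoid. So $(P+G+L)\cdot\Gamma\le2\gamma$. The curves still form a positive set for $\bfk(Z)$.

The induction hypothesis gives a bounded $\Q$-factorial model $(Z^\flat,H_Z)$. The pair $(Z^\flat,B_Z+M_Z+L)$ is $\epsilon'/4$-lc, and the trace of $P+G+L$ has degree $O(\gamma)$. Let $T\ge0$ be the trace of $P+G$ on $Z^\flat$. For a prime divisor $D$ of $Z^\flat$ we get $\beta_D-b_D=O(\gamma)<\epsilon'/2$. So \eqref{eq:beta} gives
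\begin{equation}\label{eq:ordT}
\ord_DT=\ord_DP+g_D .
\end{equation}

Consider the b-divisor $\Theta=T-P$, which satisfies $\Theta\le T$. At any prime divisor $D$ of $\bfk(Z)$, the log discrepancy of $(Z^\flat,B_Z+M_Z)$ is $1-b_D-\ord_D\Theta$. By Lemma~\ref{lem:small}, this pair stays lc when $T$ is added. Therefore
\begin{equation}\label{eq:theta}
2\ord_D\Theta\le1-b_D .
\end{equation}

\subsubsection{Lifting}
Start from a high model which maps to $Z^\flat$, and let $Y^\flat$ be a good minimal model of $K_Y+\Delta$ over $Z^\flat$. The pair $(Y^\flat,\Delta)$ is $\epsilon$-lc. Let $V$ be the trace of $\pi^*\Theta-N$ on $Y^\flat$, so that
\[
K_{Y^\flat}+\Delta+V\sim_\Q\pi^*T .
\]

We claim that $V\ge0$. Let $E$ be a prime divisor of $Y^\flat$. Over an open set $U\subset Z^\flat$ which meets the image of $E$, some multiple $q(\pi^*P+N)$ has a section $\varphi\in\K$ that does not vanish along $E$. The function $\varphi$ has no pole on the generic fiber of $Y'\to Z$, so $\varphi\in\bfk(Z)$. By \eqref{eq:ordT} and the definition of $g_D$, we have $\operatorname{div}\varphi+qT\ge0$ on $U$. Hence
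\[
q\ord_E\pi^*T\ge-\ord_E\varphi=q\ord_E(\pi^*P+N),
\]
which is the claim.

The log discrepancy of $(Y^\flat,\Delta+V)$ at any prime divisor $E$ is $a(E)-\ord_E\pi^*\Theta$. By \eqref{eq:disc} and \eqref{eq:theta}, it is at least $a(E)/2\ge\epsilon/2$. The divisor $-K_{Y^\flat}$ is big over $Z^\flat$, and $(2d+1)H_Z-T$ is ample by Lemma~\ref{lem:small}.

Add half a general member of $|\pi^*H_Z|$ to the boundary and apply (B2). We find that $Y^\flat$ is bounded and that $\deg\pi^*H_Z=O(1)$. Thus
\[
\deg(K_{Y^\flat}+\Delta)\le\deg\pi^*T=O(\gamma),\qquad\deg\Delta=O(1).
\]
So $(1-t)(B+M)$ has degree $O(\gamma)$ on $Y^\flat$. Lemma~\ref{lem:small} now completes the proof of Proposition~\ref{pro:bounded}.\qed

\subsection{Counting divisors}
Let $M$ and $R$ be as in Proposition~\ref{pro:count}. Apply Proposition~\ref{pro:bounded} with $B=0$ and $\epsilon=1/2$. On $Y^\flat$ we have $\deg M=O(1)$, hence $\deg R=O(\gamma)$. By Lemma~\ref{lem:small}, the pair $(Y^\flat,M+R)$ is $1/8$-lc, and $(2d+1)H-(K_{Y^\flat}+M_{Y^\flat}+R_{Y^\flat})$ is ample.

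The elements of $S(M+R)$ which are exceptional over $Y^\flat$ have log discrepancy at most $1$ for this pair; otherwise they would lie in the negative part. By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model $Y^\sharp\to Y^\flat$ which extracts exactly these divisors. Its crepant boundary is effective, so (B2) applies to this birational morphism. The Picard number of $Y^\sharp$ is thus smaller than some $J=J(d)$.

Every element of $S(M+R)$ is a divisor of $Y^\sharp$. On a high model $Y\to Y^\sharp$, the components of the negative part of $K_Y+M$ are numerically independent \cite[III.1.10]{Na}. They include all the exceptional divisors over $Y^\sharp$, and all the elements of $S(M+R)\setminus S(M)$. The latter are therefore independent in $N^1(Y^\sharp)$, and there are fewer than $J$ of them.\qed

\end{document}
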